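\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theostar}{Theorem}
\newtheorem{corostar}[theostar]{Corollary}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\hh{\mathfrak h}
\def\nn{\mathfrak n}
\def\eps{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Local rigidity of affine actions of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every affine action of a lattice in $\Sp(n,1)$, $n\ge 2$, or in $F_4^{-20}$ on a compact homogeneous space is locally rigid. For lattices in $\SO(n,1)$ and $\SU(n,1)$ we reach the same conclusion under a condition on highest weights. The proof rests on a spectral gap for a twisted combinatorial Laplacian.
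\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a connected Lie group with Lie algebra $\hh$, let $\Lambda$ be a cocompact lattice in $H$, and put $M=H/\Lambda$. A diffeomorphism of $M$ is \emph{affine} if it has the form $x\Lambda\mapsto hA(x)\Lambda$, where $h\in H$ and $A$ is an automorphism of $H$ preserving $\Lambda$. Its \emph{linear part} is $\Ad(h)\circ dA$. An affine action $\rho$ of a finitely generated group $\Gamma$ thus gives a representation $L\colon\Gamma\to\operatorname{GL}(\hh)$. The basic examples are actions by automorphisms of tori and nilmanifolds, and actions by left translations.

We call $\rho$ \emph{locally rigid} if, for some $k$, every $C^\infty$ action that is sufficiently $C^k$-close to $\rho$ on the generators is conjugate to $\rho$ by a $C^\infty$ diffeomorphism, which can be taken $C^1$-close to the identity.

For lattices in higher rank simple Lie groups, all affine actions are locally rigid. This is a theorem of David Fisher and Gregory Margulis \cite{FM2}, which completed a line of work that includes \cite{Hurder,KL,KS,MQ}. Its proof relies on cocycle superrigidity and on the dynamics of higher rank abelian subgroups. In this paper we consider lattices of real rank one, where such subgroups are not available.

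\subsection{Lattices with property (T)}
The rank one groups with property (T) are $\Sp(n,1)$, $n\ge2$, and $F_4^{-20}$. Extending the Fisher--Margulis theorem to their lattices is a natural problem in the Zimmer program (see the survey \cite{Fisher_survey}). The \emph{isometric} actions of these lattices are locally rigid by \cite{FM1}. For cocompact lattices there are also infinitesimal results, due to Robert Zimmer \cite{Zimmer} and to Fisher and Theron Hitchman \cite{FH}. As far as we know the problem itself has remained open. We solve it for all affine actions.

\begin{theostar}\label{theo:T}
Let $\Gamma$ be a lattice in $\Sp(n,1)$, $n\ge2$, or in $F_4^{-20}$. Every affine action of $\Gamma$ on a compact homogeneous space $H/\Lambda$ is locally rigid.
\end{theostar}

The lattice need not be cocompact, and the action need not be ergodic or have any hyperbolicity. One can take $k=22(\dim M+2)$. We do not treat the isometric extensions of affine actions, which in higher rank are also covered by \cite{FM2}.

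Our strategy comes from the work of L\'eo B\'enard and Jean Raimbault on twisted $L^2$-torsion \cite{BR}, although we use none of their statements. Building on \cite{BV}, they exploit the spectral gap created by twisting with a representation of the ambient Lie group. They move this gap from differential forms to a combinatorial Laplacian, and then use its stability under perturbation to obtain regularity. Here the twisting representation is $L$, and the twisted $L^2$-complex is the one that governs the deformations of $\rho$. The perturbation consists in passing from $L^2$ to a Sobolev space of small positive order.

Vanishing of cohomology is not enough for the nonlinear problem. Fisher's criterion \cite{Fisher_H1} also asks for a tame splitting of the deformation complex. Our main new ingredient is a weaker substitute (Proposition \ref{prop:smooth}): the $L^2$-primitive of an \emph{approximate} cocycle is a regular vector field plus a term of the size of the defect. For exact cocycles, regularity along contracted directions is a classical device (see \cite{Zimmer}). Once the approximate version is known, we conclude by an iteration of KAM type, as Danijela Damjanovi\'c and Anatole Katok did for abelian groups \cite{DK}.

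\subsection{Real and complex hyperbolic lattices}
Property (T) is needed only when the linear part has bounded constituents, so the method reaches further. Let $\Gamma$ be a lattice in a connected linear simple Lie group $G$. A representation $L$ of $\Gamma$ is \emph{standard} if on a subgroup $\Gamma_0$ of finite index we have
\[
L(\gamma)=\sigma(\gamma)\kappa(\gamma),
\]
where $\sigma$ is a continuous representation of $G$, and $\kappa$ is a bounded representation of $\Gamma_0$ commuting with $\sigma(G)$.

If $G$ is locally isomorphic to $\SO(n,1)$, $n\ge3$, or to $\SU(n,1)$, we call an irreducible complex representation of $G$ \emph{exceptional} if its highest weight is a multiple of that of $\CC^{n+1}$ or of its dual. This includes the trivial representation. For the rank one groups with property (T), no representation is called exceptional.

\begin{theostar}\label{theo:general}
Let $G$ be a connected linear simple Lie group of real rank one, not locally isomorphic to $\SL_2(\RR)$. Let $\Gamma$ be a lattice in $G$, assumed cocompact if $G$ is locally isomorphic to $\SL_2(\CC)$. Let $\rho$ be an affine action of $\Gamma$ on a compact homogeneous space. If its linear part is standard and $\sigma\otimes\CC$ has no exceptional constituent, then $\rho$ is locally rigid.
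\end{theostar}

For instance, let $n\ge4$ and let $\Gamma$ be the integral spin group of the form $x_1^2+\dots+x_n^2-x_0^2$. It acts by left multiplication on the even Clifford algebra modulo its integral points. This action on a torus contains Anosov diffeomorphisms, and it is locally rigid although $\Gamma$ does not have property (T). Since the adjoint representation has no exceptional constituent, we also get the following.

\begin{corostar}\label{coro}
Let $G$ and $\Gamma$ be as in Theorem \ref{theo:general}, and let $\Lambda$ be a cocompact lattice in $G$. The action of $\Gamma$ on $G/\Lambda$ by left translations is locally rigid.
\end{corostar}

These hypotheses cannot simply be dropped.
\begin{enumerate}
\item A torsion-free lattice in $\SL_2(\RR)$, or a torsion-free non-uniform lattice in $\SL_2(\CC)$, can be deformed in $G$ so that some translation length varies. This changes the Lyapunov exponents of the action on $G/\Lambda$.
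\item Suppose that $\Gamma$ acts by automorphisms on $\RR^m/\ZZ^m$ and that a cocycle $b$ is nonzero in $H^1(\Gamma,\RR^m)$. For small $t\ne0$ the action $x\mapsto\gamma x+tb(\gamma)$ has no fixed point, so it is not conjugate to the original one. Bending produces such classes for $\RR^{n,1}$ \cite{JM}.
\end{enumerate}

\subsection*{Organisation of the paper}
Section \ref{sec:prelim} fixes notation for affine actions. In Section \ref{sec:laplacian} we study the twisted Laplacian and prove the estimate for approximate cocycles. In Section \ref{sec:KAM} we deduce a criterion for local rigidity. In Section \ref{sec:lattices} we check it for rank one lattices and prove Theorems \ref{theo:T} and \ref{theo:general}.

\section{Preliminaries on affine actions}\label{sec:prelim}

Throughout, $\rho$ is an affine action of a finitely presented group $\Gamma$ on $M$, and $m=\dim M$. In Subsection \ref{subsec:fields} we introduce the function spaces, in Subsection \ref{subsec:chart} a chart for diffeomorphisms, and in Subsection \ref{subsec:conditions} our two hypotheses on $L$. The letter $C$ denotes constants depending only on $\rho$, on fixed auxiliary choices, and on their subscripts.

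\subsection{Vector fields}\label{subsec:fields}
An element $Y\in\hh$ acts on functions by $Yf(x)=\frac{d}{dt}\big|_{t=0}f(\exp(tY)x)$. This identifies vector fields with maps $M\to\hh$. A Euclidean norm on $\hh$ gives a Riemannian metric on $M$, whose volume is preserved by affine maps. Writing $\gamma x$ for $\rho(\gamma)x$, we have $\gamma(\exp(Y)x)=\exp(L(\gamma)Y)\gamma x$. Hence
\begin{equation}\label{commutation}
Y(f\circ\gamma^{-1})=\big((L(\gamma)^{-1}Y)f\big)\circ\gamma^{-1},
\end{equation}
and $\Gamma$ acts on vector fields by $\gamma\cdot u=L(\gamma)\,u\circ\gamma^{-1}$.

We write $|\cdot|_k$ for the $C^k$-norm. We write $\|\cdot\|_t$ for the norm of the Sobolev space $W^t$, defined by powers of the Laplace--Beltrami operator, so that $W^0=L^2$. For $N\ge1$ let $J_N$ be the spectral projection of that operator onto $[0,N^2]$. For $0\le t\le k$ we have
\begin{equation}\label{smoothing}
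\begin{gathered}
\|J_Nu\|_t\le C_tN^t\|u\|_0,\qquad \|(1-J_N)u\|_t\le N^{t-k}\|u\|_k,\\
|u|_k\le C_k\|u\|_{k+m}.
\end{gathered}
\end{equation}

\subsection{The exponential chart}\label{subsec:chart}
For a smooth vector field $u$ put $\Phi_u(x)=\exp(u(x))x$. A diffeomorphism that is $C^k$-close to the identity can be written as $\Phi_u$ with a unique small $u$, and $|u|_k$ is then small. We have
\begin{equation}\label{conjugation}
\rho(\gamma)\Phi_u\rho(\gamma)^{-1}=\Phi_{\gamma\cdot u}.
\end{equation}
If $|u|_1$ and $|v|_1$ are below a fixed small constant, then $\Phi_u\Phi_v=\Phi_{u*v}$ and $\Phi_u^{-1}=\Phi_{\bar u}$, where
\[
u*v=\log\big(\exp(u\circ\Phi_v)\exp(v)\big),\qquad \bar u=-u\circ\Phi_u^{-1}.
\]
In that range the usual tame estimates for composition and inversion (see \cite[Section II.2]{Hamilton}) and Taylor's formula give
\begin{align}
|u*v|_k&\le C_k(|u|_k+|v|_k),\qquad |\bar u|_k\le C_k|u|_k &&(k\ge1),\label{tame}\\
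|u*v-v|_k&\le C|u|_k &&(k=0,1),\label{lipschitz}\\
|u*v-u-v|_1&\le C(|u|_2+|v|_2)^2,\qquad |\bar u+u|_1\le C|u|_2^2.\label{quadratic}
\end{align}

\subsection{Two conditions on the linear part}\label{subsec:conditions}
Let $\hh_0\subset\hh$ be the subspace of vectors with bounded $\Gamma$-orbit. It carries an invariant inner product. Choose an orthonormal basis $(Z_j)$ for it and put $\square=\sum_jZ_j^2$. By \eqref{commutation}, the operator $\square$ commutes with $f\mapsto f\circ\gamma^{-1}$ for all $\gamma\in\Gamma$.

We say that $(\gamma,Y,\ell)\in\Gamma\times\hh\times\hh^*$ is a \emph{contracting triple} if there are $c>0$ and $0<\lambda<1$ such that
\[
\|L(\gamma)^{-j}Y\|\le c\lambda^j,\qquad \|\ell\circ L(\gamma)^j\|\le c\qquad(j\ge0).
\]
Our hypotheses will be the following.
\begin{itemize}
\item[(V)] $H^1(\Gamma,\hh\otimes\pi)=0$ for every unitary representation $\pi$ of $\Gamma$.
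\item[(E)] For every nonzero $\xi\in\hh^*$ vanishing on $\hh_0$ and every nonzero $v\in\hh$, there is a contracting triple with $\xi(Y)\ell(v)\ne0$.
\end{itemize}

\section{The twisted Laplacian}\label{sec:laplacian}

In this section we assume (V) and (E). In Subsection \ref{subsec:gap} we show that the combinatorial Laplacian has a spectral gap, which persists on $W^\theta$ for small $\theta>0$. In Subsection \ref{subsec:approx} we apply this to approximate cocycles.

\subsection{The spectral gap and its stability}\label{subsec:gap}
Fix a finite presentation $\Gamma=\langle S\mid R\rangle$, and let $E$ be a $\Gamma$-module. An element $z\in E^S$ extends to the free group on $S$ by the rule $z(gg')=z(g)+g\cdot z(g')$. The complex
\[
E\xrightarrow{d_0}E^S\xrightarrow{d_1}E^R,\qquad d_0u=(s\cdot u-u)_{s\in S},\quad d_1z=(z(r))_{r\in R},
\]
computes $H^1(\Gamma,E)$. We take $E=L^2(M,\hh)$ and put
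\[
\Delta=d_0d_0^*+d_1^*d_1 .
\]

Let $\mathcal A$ be the span of the operators $u\mapsto B\,u\circ\gamma^{-1}$, for $B\in\operatorname{End}(\hh)$ and $\gamma\in\Gamma$. This algebra is stable under $L^2$-adjoints. Its elements are bounded on every $W^t$ and commute with $\square$. The operators $d_i$, $d_i^*$ and $\Delta$ are matrices over $\mathcal A$.

\begin{lemma}\label{lem:gap}
The operator $\Delta$ is invertible on $L^2$, and $\Delta^{-1}$ is a norm limit of matrices over $\mathcal A$. Moreover there is $0<\theta<1$ such that $\Delta^{-1}$ is bounded on $W^\theta$.
\end{lemma}

\begin{proof}
The first step is a familiar ultrapower argument (compare \cite{BS}). If $\Delta$ is not invertible, there are unit vectors $z_j$ with $d_1z_j\to0$ and $d_0^*z_j\to0$. Let $\pi$ be an ultrapower of the unitary representation $L^2(M)$. The $z_j$ define a unit vector $z\in(\hh\otimes\pi)^S$ with $d_1z=0$ and $d_0^*z=0$. By (V) it lies in the image of $d_0$. It is also orthogonal to this image, which is absurd.

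So for small $c>0$ the operator $B=1-c\Delta$ has norm $b_0<1$ on $L^2$, and $\Delta^{-1}=c\sum_{j\ge0}B^j$. Let $b_1$ be the norm of $B$ on $W^1$. By interpolation, its norm on $W^\theta$ is at most $b_0^{1-\theta}b_1^\theta$. This is less than $1$ for small $\theta>0$, and then the series also converges on $W^\theta$.
\end{proof}

\subsection{Approximate cocycles}\label{subsec:approx}

\begin{proposition}\label{prop:smooth}
For every $z\in C^\infty(M,\hh)^S$ and $N\ge1$ there is a smooth vector field $w$ such that
\begin{align}
|w|_l&\le C_lN^{l+m}\|z\|_0 &&\text{for all } l\ge0,\label{w_size}\\
\|z-d_0w\|_0&\le C_k\big(N^{-k}\|z\|_k+\|d_1z\|_1\big) &&\text{for all even } k\ge2.\label{w_error}
\end{align}
\end{proposition}

\begin{proof}
Put $u=d_0^*\Delta^{-1}z$ and $e=\Delta^{-1}d_1^*d_1z$. Since $d_1d_0=0$, the operators $\Delta$ and $d_1^*d_1$ commute, so $z=d_0u+e$. Lemma \ref{lem:gap} gives
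\[
u\in W^\theta,\qquad \|u\|_0\le C\|z\|_0,\qquad \|e\|_\theta\le C\|d_1z\|_1 .
\]
We will show that for each even $k\ge2$ there is a decomposition
\begin{equation}\label{splitting}
u=u'+u'',\qquad \|u'\|_k\le C_k\|z\|_k,\qquad \|u''\|_0\le C_k\|e\|_\theta .
\end{equation}
The field $w=J_Nu$, which does not depend on $k$, then has the required properties. Indeed \eqref{w_size} follows from \eqref{smoothing}, and so does \eqref{w_error}, because
\[
z-d_0w=e+d_0(1-J_N)u'+d_0(1-J_N)u''.
\]

\emph{Neutral directions.} The operator $K=d_0^*\Delta^{-1}$ is a norm limit of matrices over $\mathcal A$, and these commute with $\square$. Hence $\square^{k/2}u=K\square^{k/2}z$ as distributions, and
\begin{equation}\label{neutral}
\|\square^{k/2}u\|_0\le C_k\|z\|_k .
\end{equation}

\emph{Contracted directions.} Fix a contracting triple $(\gamma,Y,\ell)$ and a word $g$ representing $\gamma$. For a vector field $f$, equation \eqref{commutation} gives
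\[
Y^i\,\ell(\gamma^j\cdot f)=\Big((L(\gamma)^{-j}Y)^i\,(\ell\circ L(\gamma)^j)(f)\Big)\circ\gamma^{-j}.
\]
Composition with $\gamma^{-j}$ preserves the $L^2$-norm, so
\begin{equation}\label{decay}
\|Y^i\ell(\gamma^j\cdot f)\|_0\le C_i\lambda^{ij}\|f\|_i\qquad(i,j\ge0).
\end{equation}
Consider the operator $T_jf=Y\ell(\gamma^j\cdot f)$. The case $i=0$ of \eqref{decay} shows that it has norm at most $C$ from $W^0$ to $W^{-1}$. The case $i=1$ shows that it has norm at most $C\lambda^j$ from $W^1$ to $W^{-1}$. By interpolation,
\begin{equation}\label{weak_decay}
\|T_jf\|_{-1}\le C\lambda^{\theta j}\|f\|_\theta .
\end{equation}

From $d_0u=z-e$ we get $\gamma\cdot u-u=z(g)-e(g)$. Therefore, for all $n\ge1$,
\[
T_0u=T_nu-\sum_{j<n}T_jz(g)+\sum_{j<n}T_je(g).
\]
By \eqref{weak_decay}, as $n\to\infty$ the term $T_nu$ tends to $0$ and both sums converge in $W^{-1}$. This is where we need $\theta>0$. Applying $Y^{k-1}$ to the limit we obtain
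\begin{equation}\label{contracted}
Y^k\ell(u)=-\sum_{j\ge0}Y^k\ell(\gamma^j\cdot z(g))+Y^{k-1}\sum_{j\ge0}T_je(g).
\end{equation}
By \eqref{decay} the first term has $L^2$-norm at most $C_k\|z\|_k$. By \eqref{weak_decay} the second has $W^{-k}$-norm at most $C_k\|e\|_\theta$.

\emph{Ellipticity.} By (E) and the compactness of spheres, finitely many contracting triples $(\gamma_i,Y_i,\ell_i)$ suffice for all the pairs $(\xi,v)$ in (E). Consider the differential operator of order $k$
\[
Pf=\big(\square^{k/2}f,\ (Y_i^k\ell_i(f))_i\big).
\]
Up to sign, its principal symbol at $\xi\in\hh^*\setminus\{0\}$ is the real linear map
\[
v\mapsto\Big(\big(\textstyle\sum_j\xi(Z_j)^2\big)^{k/2}v,\ (\xi(Y_i)^k\ell_i(v))_i\Big).
\]
This map is injective: use the first component if $\xi|_{\hh_0}\ne0$, and the others if $\xi|_{\hh_0}=0$. So $P^*P$ is elliptic. Hence there are a pseudodifferential operator $Q$ of order $-k$ and a smoothing operator $Q'$ with $QP+Q'=1$.

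By \eqref{neutral} and \eqref{contracted} we can write $Pu=p'+p''$, with $\|p'\|_0\le C_k\|z\|_k$ and $\|p''\|_{-k}\le C_k\|e\|_\theta$. Then $u'=Qp'+Q'u$ and $u''=Qp''$ satisfy \eqref{splitting}.
\end{proof}

\section{A criterion for local rigidity}\label{sec:KAM}

In this section we prove the following theorem. Subsection \ref{subsec:step} describes one step of the iteration, and Subsection \ref{subsec:convergence} proves convergence. We put $q=m+2$.

\begin{theorem}\label{criterion}
An affine action of a finitely presented group whose linear part satisfies \emph{(V)} and \emph{(E)} is locally rigid. It suffices that the perturbation be small in $C^{22q}$.
\end{theorem}

\subsection{The inductive step}\label{subsec:step}
Let $\alpha$ be a smooth action close to $\rho$. Define $z\in C^\infty(M,\hh)^S$ by $\alpha(s)=\Phi_{z_s}\rho(s)$, and assume that $|z|_2$ is small.

Let $r\in R$. Using \eqref{conjugation}, move all the factors $\rho(s)^{\pm1}$ to the right in the identity $\alpha(r)=\mathrm{id}$. We find that a $*$-product of translates of the $z_s$ and $\bar z_s$ vanishes. If we replace $*$ by $+$ and $\bar z_s$ by $-z_s$, this product becomes $z(r)$. So \eqref{tame} and \eqref{quadratic} give
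\begin{equation}\label{defect}
\|d_1z\|_1\le C|z|_2^2 .
\end{equation}

Given $N\ge1$, take $w$ as in Proposition \ref{prop:smooth}. If $|w|_2$ is small, the action $\alpha'=\Phi_w\alpha\Phi_w^{-1}$ corresponds to the cochain
\[
z'_s=w*z_s*(s\cdot\bar w).
\]
Again by \eqref{tame} and \eqref{quadratic},
\begin{equation}\label{new}
\|z'-(z-d_0w)\|_0\le C(|z|_2+|w|_2)^2 .
\end{equation}

Let $k\ge q$ be even, and put $\eps=\|z\|_0$ and $\tau=N^{-k}|z|_k$. Write $z=J_Nz+(1-J_N)z$. Then \eqref{smoothing} and \eqref{w_size} give
\begin{equation}\label{C2}
|z|_2+|w|_2\le C_kN^q(\eps+\tau).
\end{equation}
Combining \eqref{w_error}, \eqref{defect}, \eqref{new} and \eqref{C2} gives the first estimate below. The second follows from \eqref{tame} and \eqref{w_size}.
\begin{align}
\|z'\|_0&\le C_k\big(\tau+N^{2q}(\eps+\tau)^2\big),\label{low}\\
|z'|_k&\le C_k\big(|z|_k+N^{k+m}\eps\big).\label{high}
\end{align}

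\subsection{Convergence}\label{subsec:convergence}
Take $N_0$ large and put $N_{j+1}=N_j^{3/2}$. Starting from $\alpha_0=\alpha$, we perform the step above with $N=N_j$. We obtain actions $\alpha_j$, cochains $z_j$ and fields $w_j$, and we write $\eps_j=\|z_j\|_0$.

We first claim that, for $k=22q$,
\begin{equation}\label{induction}
\eps_j\le N_j^{-5q},\qquad N_j^{-k}|z_j|_k\le N_j^{-10q}.
\end{equation}
This holds for $j=0$ if $\alpha$ is close enough to $\rho$ in $C^{22q}$. Suppose that it holds for $j$. By \eqref{C2} we have $|z_j|_2+|w_j|_2\le CN_j^{-4q}$, so the next step is defined. By \eqref{low} and \eqref{high},
\[
\eps_{j+1}\le CN_j^{-8q},\qquad N_{j+1}^{-k}|z_{j+1}|_k\le CN_j^{-11q}N_j^{m-5q}=CN_j^{-15q-2}.
\]
If $N_0$ is large, these bounds are at most $N_{j+1}^{-5q}$ and $N_{j+1}^{-10q}$ respectively. This proves the claim.

Next we show that $\eps_j=O(N_j^{-A})$ for every $A$. From here on the implied constants may depend on $\alpha$. For any even $k\ge q$, \eqref{high} and \eqref{induction} give $|z_{j+1}|_k\le C_k(|z_j|_k+N_j^k)$. Since $N_{j+1}/N_j\to\infty$, it follows that $|z_{j+1}|_k=O(N_j^k)$, that is,
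\[
N_j^{-k}|z_j|_k=O(N_j^{-k/3}).
\]
Suppose that $\eps_j=O(N_j^{-A})$ with $A\ge5q$. Applying \eqref{low} with $k\ge6A$ we get
\[
\eps_{j+1}=O(N_j^{2q-2A})=O(N_{j+1}^{-16A/15}).
\]
So the exponent can be increased indefinitely. By \eqref{w_size}, $|w_j|_l\to0$ for every $l$.

Finally put $\psi_0=w_0$ and $\psi_j=w_j*\psi_{j-1}$, so that $\alpha_{j+1}=\Phi_{\psi_j}\alpha\Phi_{\psi_j}^{-1}$. By \eqref{lipschitz},
\[
|\psi_j|_1\le CN_0^{-4q},\qquad |\psi_j-\psi_{j-1}|_0\le CN_j^{-4q}.
\]
By \eqref{tame}, for each $l$ the norms $|\psi_j|_l$ grow at most exponentially in $j$. Now $N_j$ grows doubly exponentially, so the inequality $|f|_l^2\le C_l|f|_0|f|_{2l}$ shows that $\psi_j$ converges in $C^\infty$. The limit $\psi$ satisfies $|\psi|_1\le CN_0^{-4q}$, so $\Phi_\psi$ is a smooth diffeomorphism that is $C^1$-close to the identity. As $|z_j|_2\to0$, we have $\Phi_\psi\alpha\Phi_\psi^{-1}=\rho$. This proves Theorem \ref{criterion}.

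\section{Rank one lattices}\label{sec:lattices}

From now on $G$ and $\Gamma$ are as in Theorem \ref{theo:general}. The group $\Gamma$ is finitely presented (see \cite{GR} for the non-uniform case). In Subsection \ref{subsec:E} we check condition (E). In Subsection \ref{subsec:proofs} we deduce the main theorems from the following lemma, whose proof occupies Subsection \ref{subsec:vanishing}.

\begin{lemma}\label{vanishing}
Let $(\sigma,V)$ be an irreducible complex representation of $G$ that is not exceptional. Then $H^1(\Gamma,V\otimes\pi)=0$ for every unitary representation $\pi$ of $\Gamma$.
\end{lemma}

For cocompact lattices this follows from the method of \cite{FH}, and for trivial $\pi$ such results go back to Raghunathan \cite{Rag65,Rag67}. The part that needs a further argument is the treatment of cusps when $\pi$ is arbitrary.

\subsection{Contracting triples}\label{subsec:E}

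\begin{lemma}\label{lem:E}
Every standard representation $L$ of $\Gamma$ on $\hh$ satisfies \emph{(E)}.
\end{lemma}

\begin{proof}
Write $L=\sigma\kappa$ on $\Gamma_0$ and choose a loxodromic element $\gamma_0\in\Gamma_0$. Let $a\in G$ be its hyperbolic part, and let $\hh^+$ be the sum of the eigenspaces of $\sigma(a)$ with eigenvalue $>1$. For $\gamma_1\in\Gamma_0$, the map $L(\gamma_1\gamma_0\gamma_1^{-1})$ is the product of $\sigma(\gamma_1a\gamma_1^{-1})$ and a commuting map with bounded powers. Hence
\[
\big(\gamma_1\gamma_0\gamma_1^{-1},\ \sigma(\gamma_1)Y,\ \ell\circ\sigma(\gamma_1)^{-1}\big)
\]
is a contracting triple whenever $Y\in\hh^+$ and $\ell$ vanishes on $\hh^+$.

Let $\xi$ and $v$ be as in (E). Since $G$ is simple, $\sigma(a)$ has determinant $1$ on each $G$-invariant subspace, and it acts nontrivially on each nontrivial irreducible one. This has two consequences.

First, $\sigma(G)\hh^+$ spans the sum of the nontrivial constituents of $\sigma$. The $G$-fixed vectors lie in $\hh_0$, so $\xi$ does not vanish on this sum. Thus $f_1(g)=\xi(\sigma(g)Y)$ is not identically zero for some $Y\in\hh^+$.

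Second, $\sigma(G)v$ is not contained in $\hh^+$. Thus $f_2(g)=\ell(\sigma(g)^{-1}v)$ is not identically zero for some $\ell$ vanishing on $\hh^+$.

Both functions are analytic on the connected group $G$, so $f_1f_2$ is a nonzero matrix coefficient of $\sigma\otimes\sigma^*$. By the Borel density theorem it is nonzero at some $\gamma_1\in\Gamma_0$. This gives the required triple.
\end{proof}

\subsection{Proof of the main theorems}\label{subsec:proofs}

\subsubsection{Proof of Theorem \ref{theo:general}}
As a $\Gamma_0$-module, $\hh\otimes\CC$ is a sum of modules $V_i\otimes\kappa_i$, where the $V_i$ are the constituents of $\sigma\otimes\CC$ and the $\kappa_i$ are unitary. Lemma \ref{vanishing}, applied to $\Gamma_0$ and $\kappa_i\otimes\pi$, shows that $H^1(\Gamma_0,\hh\otimes\pi)=0$. Restriction to a subgroup of finite index is injective on cohomology, so (V) holds. Condition (E) is Lemma \ref{lem:E}, and we conclude by Theorem \ref{criterion}.

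\subsubsection{Proof of Theorem \ref{theo:T}}
Here $G$ is simply connected, has property (T), and has no exceptional representations. It suffices to check the known fact that every finite-dimensional real representation $L$ of $\Gamma$ is standard. We use Corlette's theorem \cite{Corlette}: a Zariski-dense homomorphism from a lattice in $G$ to a noncompact adjoint simple real Lie group extends continuously to $G$.

Suppose first that $L$ is irreducible. The Zariski closure of its image is reductive, and its identity component is semisimple because subgroups of finite index in $\Gamma$ have finite abelianisation. After passing to such a subgroup, apply Corlette's theorem to each noncompact simple factor of the adjoint group. Lift the resulting homomorphism to a representation $\sigma$ of $G$. Then $\kappa(\gamma)=\sigma(\gamma)^{-1}L(\gamma)$ lies in the product of the centre and the compact factors. This product is compact and centralises $\sigma(G)$, so $L$ is standard.

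If $L_1$ and $L_2$ are standard, so is $\operatorname{Hom}(L_2,L_1)$. Its first cohomology vanishes by the preceding proof, so every extension of $L_2$ by $L_1$ splits. The general case follows by induction on the dimension.

\subsection{Proof of Lemma \ref{vanishing}}\label{subsec:vanishing}
If $\sigma$ is trivial then $G$, and hence $\Gamma$, has property (T), and the lemma is Delorme's theorem (see \cite{BHV}). So we assume that $\sigma$ is nontrivial. We may pass to a subgroup of finite index. We thus assume that $\Gamma$ is torsion-free and that the stabiliser of each cusp is a cocompact lattice in a maximal unipotent subgroup of $G$ \cite{GR}.

Let $X=G/K$ be the symmetric space, with base point $o$, and let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Give $V$ an inner product for which $\mathfrak k$ acts by skew-adjoint and $\mathfrak p$ by self-adjoint operators. Put $E=V\otimes\pi$. The norms $\|v\|_{go}=\|\sigma(g)^{-1}v\|$ define a metric on the associated flat bundle over $\Gamma\backslash X$.

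A cocycle $\Gamma\to E$ defines an affine action on $E$, and we must find a fixed point. A partition of unity gives a smooth map $F\colon X\to E$ that is equivariant for this affine action. Its differential $dF$ is a closed $1$-form on $\Gamma\backslash X$ with values in the flat bundle.

\subsubsection{The analytic gap}\label{analytic}
Let $(X_i)$ be an orthonormal basis of $\mathfrak p$, and let $\Theta=\sum_iX_i^*\wedge\sigma(X_i)$. By Matsushima and Murakami \cite{MM}, the Hodge Laplacian on $V$-valued forms on $X$ is the sum of a nonnegative operator of the form $DD^*+D^*D$ and the algebraic operator $\Theta\Theta^*+\Theta^*\Theta$. In degree $0$ the latter is $\sum_i\sigma(X_i)^2$, which is positive definite. In degree $1$ it is positive definite because $\sigma$ is not exceptional; this is Raghunathan's theorem \cite{Rag65}.

The decomposition is an identity between differential operators on $X$, so it is unchanged by tensoring with $\pi$. Hence there is $c>0$ such that
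\begin{equation}\label{bochner}
\|d\varphi\|_{L^2}^2+\|d^*\varphi\|_{L^2}^2\ge c\|\varphi\|_{L^2}^2
\end{equation}
for compactly supported smooth $E$-valued forms of degree $0$ or $1$ on $\Gamma\backslash X$. As $\Gamma\backslash X$ is complete, \eqref{bochner} extends to all $\varphi$ such that $\varphi$, $d\varphi$ and $d^*\varphi$ are square-integrable. So $d$ has closed range on $L^2$-sections, and a closed $L^2$-form of degree $1$ orthogonal to this range is zero.

If $dF$ is square-integrable, it follows that $dF=df$ for a section $f$. The map $F-f$ is then constant, and its value is a fixed point. This settles the cocompact case. In general it remains to modify $F$ in each cusp so that $dF$ becomes square-integrable.

\subsubsection{Normalisation on a horosphere}
Fix a cusp. Let $U$ be the corresponding unipotent group, $\nn$ its Lie algebra and $\Gamma_U=\Gamma\cap U$. Choose $a_t=\exp(tT)$, with $T\in\mathfrak p$, so that $\operatorname{ad}T$ is positive on $\nn$ and the cusp is the quotient by $\Gamma_U$ of $\{na_to: n\in U,\ t\ge0\}$. The volume form there is a multiple of $e^{-2\delta_0t}\,dn\,dt$, where $2\delta_0=\operatorname{tr}(\operatorname{ad}T|_\nn)$.

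We use the reduction to Lie algebra cohomology that underlies the Rumin complex \cite{Rumin}. Trivialise $E$-valued forms on $U$ by left translations, multiplying their value at $n$ by $\sigma(n)^{-1}$. They become maps $U\to\bigwedge\nn^*\otimes V\otimes\pi$, and the differential becomes $d=\partial+\nabla$. Here $\partial$ is the differential of the Lie algebra complex $\bigwedge\nn^*\otimes V$, and $\nabla=\sum_iY_i^*\wedge Y_i$ for a basis $(Y_i)$ of left-invariant vector fields.

The operator $\partial$ preserves $T$-weights, while $\nabla$ strictly lowers them. Choose an inner product for which the weight spaces are orthogonal. Let $h$ be the Moore--Penrose inverse of $\partial$, and put $\Pi=1-\partial h-h\partial$. This is a projection onto a copy of $H^*(\nn,V)$. Both $h$ and $\Pi$ preserve weights. In particular $h\nabla$ is nilpotent, and $(1+h\nabla)^{-1}$ is a left-invariant differential operator.

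Let $F_0(n)=F(no)$ and $\eta=(1+h\nabla)^{-1}h\,dF_0$. This is an $E$-valued function on $U$, equivariant for the linear action of $\Gamma_U$. It takes values in the image of $h$, on which $h\partial$ is the identity. So $h\,d\eta=(1+h\nabla)\eta=h\,dF_0$. Replacing $F_0$ by $F_0-\eta$, we may assume that $h\,dF_0=0$.

Any closed form $\omega$ with $h\omega=0$ satisfies $\omega=\Pi\omega+h\partial\omega=\Pi\omega-h\nabla\omega$. Therefore
\begin{equation}\label{rumin}
\omega=(1+h\nabla)^{-1}\Pi\omega .
\end{equation}

\subsubsection{Extension to the cusp}
For $g=na_t$ with $t\ge0$, define $F_g\colon U\to E$ by
\[
F_g(y)=\sigma(g)^{-1}F_0(na_tya_{-t}).
\]
In our trivialisation, $dF_g(y)=a_{-t}\cdot dF_0(na_tya_{-t})$, where $a_{-t}$ acts on $\nn^*\otimes V$. In particular $h\,dF_g=0$, so \eqref{rumin} applies to $dF_g$.

The norm of the trivialised form $dF_0$ is $\Gamma_U$-invariant, hence bounded. Let $\nu$ be the smallest eigenvalue of $T$ on $H^1(\nn,V)$. Then $\sup_U\|\Pi\,dF_g\|\le Ce^{-\nu t}$, where constants may now depend on $F$.

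A function $\chi\in C_c^\infty(U)$ of integral zero is the divergence of a compactly supported smooth vector field. So $\int F_g\chi$ is the pairing of $dF_g$ with a test form that does not depend on $g$. Substitute \eqref{rumin}, and integrate by parts to move all derivatives onto this test form. We get
\begin{equation}\label{test}
\Big\|\int_UF_g(y)\chi(y)\,dy\Big\|\le C_\chi e^{-\nu t}.
\end{equation}

Now fix $\phi\in C_c^\infty(U)$ of integral $1$, and put
\[
\widetilde F(na_to)=\int_UF_0(na_tya_{-t})\phi(y)\,dy .
\]
This map is smooth and equivariant for the affine action of $\Gamma_U$. For $p=n'a_{t'}$ we have
\[
\sigma(g)^{-1}\widetilde F(gpo)=\int_UF_g(y)\phi_p(y)\,dy,
\]
where $\phi_p\,dy$ is the image of $\phi\,dy$ under $y\mapsto n'a_{t'}ya_{-t'}$. Each $\phi_p$ has integral $1$, so the derivatives of $\phi_p$ at $p=1$ are fixed test functions of integral zero. By \eqref{test}, the norm of $d\widetilde F$ at $go$ is at most $Ce^{-\nu t}$. Hence $d\widetilde F$ is square-integrable on the cusp provided that
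\begin{equation}\label{weights}
\nu+\delta_0>0 .
\end{equation}

\subsubsection{Conclusion of the proof of Lemma \ref{vanishing}}
Choose a Cartan subalgebra containing $T$, and a system of positive roots for which $T$ is dominant. Let $\delta$ be the half-sum of the positive roots, so that $\delta(T)=\delta_0$, and let $\mu$ be the highest weight of $V$. By Kostant's theorem \cite{Kostant}, the eigenvalues of $T$ on $H^1(\nn,V)$ are the numbers
\[
(\mu+\delta)(s_\beta T)-\delta_0,
\]
where $\beta$ runs over the simple roots with $\beta(T)>0$. So we need $(\mu+\delta)(s_\beta T)>0$. Note that $\mu+\delta$ is strictly dominant.

Suppose that $G$ and $K$ have the same rank. Then there is a real root, so $T$ is a positive multiple of a dominant coroot. As $G$ is not locally $\SL_2(\RR)$, the root system is irreducible of rank at least $2$, and this coroot is not simple. Thus $s_\beta T$ is a positive multiple of a positive coroot, and the inequality holds.

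Otherwise $G$ is locally $\SO(2l-1,1)$, and $l\ge3$ because we have excluded cusps for $\SL_2(\CC)$. In the usual coordinates for $D_l$ we can take $T=e_1$. Then $\beta=e_1-e_2$ and $s_\beta T=e_2$. The inequality follows from $(\mu+\delta)_2>|(\mu+\delta)_l|$.

This proves \eqref{weights}. In each cusp we now replace $F$ by an affine combination of $F$ and $\widetilde F$, using a cutoff function of $t$, which equals $\widetilde F$ for large $t$. The resulting equivariant map has a square-integrable differential. By \ref{analytic} the affine action has a fixed point, and the lemma is proved.

\end{document}
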